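\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\sq}{\sqrt{-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\rmin}{\operatorname{\widetilde{\min}}}

\begin{document}

\title{Hermitian metrics with positive second Ricci curvature}
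\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By the vanishing theorem of Liu and Yang, a compact Hermitian manifold with $p$-positive second Ricci-Chern curvature has no holomorphic forms of degree at least $p$. We determine, for every $p$, which compact K\"ahler manifolds carry such a Hermitian metric: they are those whose rational quotient has dimension less than $p$. In particular, a compact K\"ahler manifold has a Hermitian metric with positive second Ricci-Chern curvature if and only if it is projective and rationally connected. The metric is built near one rational curve, and the construction works on any compact complex manifold. As an application, every finitely presented group is the fundamental group of a compact Hermitian threefold with positive second Ricci-Chern curvature.
\end{abstract}

\section{Introduction}

Bochner's method shows that positive Ricci curvature rules out holomorphic forms on a compact K\"ahler manifold, and Yau's theorem tells us exactly where this hypothesis can be met, namely on Fano manifolds. For a Hermitian metric $g$, the curvature which enters the Bochner formula is the second Ricci-Chern curvature
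\[
\Theta^{(2)}_{k\bar\ell}=g^{i\bar j}\Theta_{i\bar jk\bar\ell}.
\]
It need not represent a cohomology class, and Yau's theorem does not apply to it.

A Hermitian form is called \emph{$p$-positive} if any $p$ of its eigenvalues have positive sum. The terms $p$-nonnegative, $p$-negative and $p$-nonpositive are defined in the same way. Extending work of Kobayashi-Wu (\cite{KW}) and Gauduchon (\cite{Ga2}), Liu and Yang proved the following (\cite[Theorem 1.1]{LY}). Let $E$ be a Hermitian vector bundle with a metric connection over a compact Hermitian manifold $(M,\omega)$. If $\Tr_\omega R^E$ is $p$-nonpositive everywhere and $p$-negative somewhere, then $\Lambda^qE$ has no nonzero $\bp_E$-closed section for $q\geq p$. For the cotangent bundle this says that
\begin{equation}\label{LYvan}
\Theta^{(2)}\text{ is $p$-positive}\quad\Longrightarrow\quad H^0(M,\Omega^q_M)=0\ \text{ for all }q\geq p .
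\end{equation}

In this paper, we turn \eqref{LYvan} into an equivalence for all $1\leq p\leq n$. All compact manifolds are assumed to be connected. Recall that a compact complex manifold is in the Fujiki class $\mathcal C$ if it is bimeromorphic to a compact K\"ahler manifold. Such a manifold has a rational quotient, or MRC fibration, $M\dashrightarrow Z$ (see Section~\ref{sec:van}).

\begin{theorem}\label{main}
Let $M$ be a compact K\"ahler manifold, or more generally a manifold in the class $\mathcal C$, of dimension $n$. For $1\leq p\leq n$, the following conditions are equivalent:
\begin{description}
\item[(1)] $M$ has a Hermitian metric whose second Ricci-Chern curvature $\Theta^{(2)}$ is $p$-positive everywhere;
\item[(2)] there are Hermitian metrics $\omega$ on $M$ and $h$ on $T^{1,0}M$ such that $\Tr_\omega\Theta^h$ is $p$-nonnegative everywhere and $p$-positive at some point;
\item[(3)] $H^0\big(M,(\Omega^q_M)^{\otimes m}\otimes L^{-1}\big)=0$ for all $q\geq p$, all $m\geq1$ and all pseudo-effective line bundles $L$;
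\item[(4)] the base $Z$ of the rational quotient of $M$ has dimension less than $p$;
\item[(5)] $M$ contains a smooth rational curve whose normal bundle is $\bigoplus\sO(a_i)$, where all $a_i\geq0$ and fewer than $p$ of the $a_i$ are zero.
\end{description}
\end{theorem}

\begin{corollary}\label{RC}
A compact K\"ahler manifold admits a Hermitian metric with $\Theta^{(2)}>0$ if and only if it is projective and rationally connected.
\end{corollary}

The passage from curvature to rational curves is known in many forms. Yang (\cite{Y1}, \cite{Y2}) proved the ``only if'' part of Corollary \ref{RC}, and also (2)$\Rightarrow$(4) for $p=1$ on K\"ahler manifolds, following Campana-Demailly-Peternell (\cite{CDP}). For K\"ahler metrics with $p$-positive Ricci curvature, see Heier-Wong (\cite{HW}) and Zhang-Zhang (\cite{ZZ}). The case $p=n$ concerns the Chern scalar curvature, and follows from \cite{CRS}, \cite{Y3} and \cite{Ou}.

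Our contribution is the existence of the metric in (1). For $p=1$ this is the converse to Yang's theorem; compare the conjecture of Yang mentioned by Lee-Li (\cite{LL}), who deformed quasi-positive $\Theta^{(2)}$ to positive $\Theta^{(2)}$. The closest earlier results are the following.
\begin{description}
\item[(a)] Li-Zhang-Zhang (\cite{LZZ}) proved that a rationally connected projective manifold has \emph{two} metrics $\omega$ and $h$ with $\Tr_\omega\Theta^h>0$.
\item[(b)] Qing-Sun-Zhou (\cite{QSZ}) proved the stronger statement that its tangent bundle has a \emph{uniformly RC-positive} metric $h$. This means that at each point there is a tangent vector $v$ for which $\Theta^h(v,\bar v,\cdot,\cdot)$ is positive definite.
\end{description}
In both results, the metric used to take the trace is unrelated to the metric whose curvature is taken. For $\Theta^{(2)}$ the two must coincide, so that neither can be held fixed while one solves for the other. Corollary \ref{RC}, (a) and (b) are all realized by the single metric in the next theorem, which needs no K\"ahler assumption.

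\begin{theorem}\label{exist}
Let $M$ be any compact complex manifold of dimension $n$, and let $1\leq p\leq n$. Suppose that $M$ contains a smooth rational curve as in Theorem \ref{main}(5). Then $M$ has a Hermitian metric such that
\begin{description}
\item[(1)] $\Theta^{(2)}$ is $p$-positive everywhere;
\item[(2)] at each point there is a tangent vector $v$ for which $\Theta(v,\bar v,\cdot,\cdot)$ is $p$-positive.
\end{description}
\end{theorem}

The proof starts from an explicit metric on the normal bundle of the curve. On each positive summand it is a thin copy of Hamilton's cigar. This metric has $p$-positive $\Theta^{(2)}$, and it carries a function which is strictly superharmonic far from the curve. We modify the metric so that it is asymptotically invariant under dilations, and transplant it to $M$ at a very small scale. The superharmonic function then becomes a very large conformal factor, which dominates the curvature on the rest of $M$. Conformal changes are used in a similar spirit in \cite{Y3}, \cite{LL} and \cite{QSZ}, and the construction in \cite{QSZ} also starts from an embedded very free curve.

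A compact K\"ahler manifold with a Hermitian metric satisfying $\Theta^{(2)}>0$ is simply connected (\cite{Y1}). Without the K\"ahler assumption there is no restriction on the fundamental group.

\begin{corollary}\label{groups}
For every $n\geq3$, every finitely presented group is the fundamental group of a compact Hermitian manifold of dimension $n$ with $\Theta^{(2)}>0$.
\end{corollary}

\begin{remark}
The implications (5)$\Rightarrow$(1)$\Rightarrow$(2)$\Rightarrow$(3) of Theorem \ref{main} hold on every compact complex manifold. Outside the class $\mathcal C$, (1) does not imply (5) (Example \ref{hopf}), and we do not know whether (2) implies (1). We do not treat the existence of metrics with negative $\Theta^{(2)}$.
\end{remark}

\section{Chern curvature and conformal changes}

Let $g$ be a Hermitian metric on a complex manifold of dimension $n$. Its Chern curvature is
\begin{equation}\label{chern}
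\Theta_{i\bar jk\bar\ell}=-\frac{\p^2g_{k\bar\ell}}{\p z^i\p\bar z^j}
+g^{\alpha\bar\beta}\frac{\p g_{k\bar\beta}}{\p z^i}\frac{\p g_{\alpha\bar\ell}}{\p\bar z^j}.
\end{equation}
For a vector $v$ of type $(1,0)$ and a real function $u$, we write
\[
\Theta_v=\big(\Theta_{i\bar jk\bar\ell}\,v^i\bar v^j\big)_{k,\ell},\qquad
u_{v\bar v}=u_{i\bar j}v^i\bar v^j,\qquad \Delta u=\Delta_gu=g^{i\bar j}u_{i\bar j}.
\]
The sum of the $p$ smallest eigenvalues of a Hermitian form with respect to $g$ is denoted by $\sigma_p$. If $\lambda_1\leq\dots\leq\lambda_n$ and $\lambda_1+\dots+\lambda_p\geq0$, then $\lambda_j\geq0$ for $j\geq p$. Hence
\begin{equation}\label{mono}
\sigma_p\geq0\quad\Longrightarrow\quad\sigma_q\geq\sigma_p\ \text{ for }q\geq p.
\end{equation}
The following quantity lets us treat both conclusions of Theorem \ref{exist} at once.

\begin{definition}
For fixed $p$, we set
\[
P(g,u)=\min\Big\{\sigma_p(\Theta^{(2)})-p\Delta u,\ \ \max_{|v|_g=1}\big(\sigma_p(\Theta_v)-p\,u_{v\bar v}\big)\Big\}.
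\]
It is a Lipschitz function of the components of $\Theta$ and of $(u_{i\bar j})$ in a unitary frame.
\end{definition}

\begin{lemma}\label{conf}
There is a constant $C_n$, depending only on $n$, such that the following hold.
\begin{description}
\item[(1)] If $P(g,u)>0$ everywhere, then $e^ug$ satisfies both conclusions of Theorem \ref{exist}.
\item[(2)] At a point where $\Delta u\leq0$, we have $P(g,u)\geq-C_n|\Theta|_g-\frac1n\Delta u$.
\item[(3)] At every point, $P(g,u)\leq C_n|\Theta|_g-p\Delta u$.
\end{description}
\end{lemma}

\begin{proof}
By \eqref{chern}, the curvature of $e^ug$ is $e^u(\Theta_{i\bar jk\bar\ell}-u_{i\bar j}g_{k\bar\ell})$. Its second Ricci-Chern curvature is therefore $\Theta^{(2)}-(\Delta u)g$, and (1) follows. For (2), choose a unit vector $v$ with $u_{v\bar v}\leq\frac1n\Delta u$. Part (3) is clear.
\end{proof}

We recall Gauduchon's theorem (\cite{Ga1}). On a compact complex manifold, each Hermitian metric is conformal to a metric $\omega_G$ with $\p\bp\omega_G^{n-1}=0$. Moreover, the equation $\Delta_{\omega_G}f=\psi$ is solvable if and only if $\int_M\psi\,\omega_G^n=0$.

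\begin{lemma}\label{super}
Let $(M,g)$ be a compact Hermitian manifold and $K\neq M$ a compact subset. There is $f\in C^\infty(M,\R)$ with $\Delta_gf=-1$ on $K$.
\end{lemma}

\begin{proof}
We have $\Delta_g=e^\varphi\Delta_{\omega_G}$ for some function $\varphi$. Take $\psi=-e^{-\varphi}$ on $K$, and adjust $\psi$ on $M\setminus K$ so that its integral vanishes.
\end{proof}

We also use a regularized minimum. Given $\tau>0$, choose a smooth convex function $\beta$ on $\R$ with $\beta(x)=|x|$ for $|x|\geq\tau$, and put
\[
\rmin(f_1,f_2)=\tfrac12\big(f_1+f_2-\beta(f_1-f_2)\big).
\]
This equals $\min(f_1,f_2)$ where $|f_1-f_2|\geq\tau$. Since $|\beta'|\leq1$ and $\beta''\geq0$,
\begin{equation}\label{regmin}
\Delta\rmin(f_1,f_2)\leq\max(\Delta f_1,\Delta f_2).
\end{equation}

\section{Curvature of model metrics on normal bundles}\label{sec:model}

\subsection{The model metrics}

Let $n\geq2$, $1\leq p\leq n$ and $r=n-p$. Fix integers $a_1,\dots,a_r\geq1$, and put $a_i=0$ for $r<i\leq n-1$. We use the same letters for the following bundles over $\PP^1$ and for their total spaces:
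\[
N^+=\bigoplus_{i\leq r}\sO(a_i),\qquad N=\bigoplus_{i\leq n-1}\sO(a_i)=N^+\times\C^{p-1}.
\]
Let $z$ be the affine coordinate on $\PP^1$, let $w_i$ be the standard fibre coordinates, and set $H=1+|z|^2$. The standard metric on $\sO(a_i)$ is $H^{-a_i}|w_i|^2$, and its Chern connection gives the form
\[
Dw_i=dw_i-a_iH^{-1}w_i\bar z\,dz .
\]
For a parameter $0\leq\kappa\leq1$ we define
\[
s_i=\begin{cases}H^{-a_i}|w_i|^2,&i\leq r,\\ (\re w_i)^2,&i>r,\end{cases}
\qquad s=\sum_is_i,\qquad \ell=1+\kappa s,\qquad q_i=s_i+\ell .
\]
Note that for all $i$ and $k$,
\begin{equation}\label{kq}
\kappa q_k\leq2\ell\leq2q_i .
\end{equation}
We fix
\[
\eps=\Big(2+\sum_ia_i^2\Big)^{-1},\qquad\gamma=\frac\eps2\leq\frac14 .
\]
Put $\eps_i=\eps$ for $i\leq r$ and $\eps_i=A$ for $i>r$, where $A\geq1$ will be chosen later. The model metric and the model function are
\begin{equation}\label{model}
g_\kappa=\frac{dz\otimes d\bar z}{H^2}+\sum_i\frac{\eps_i\,Dw_i\otimes\overline{Dw_i}}{H^{a_i}\,q_i},
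\qquad V_\kappa=\sum_iq_i^\gamma .
\end{equation}
They are smooth on all of $N$, and $V_\kappa\geq\max(1,s^\gamma)$. They are invariant under $SU(2)$ and under imaginary translations of the $w_i$ with $i>r$. It is thus enough to compute on the fibre $z=0$, where $g_\kappa$ is the diagonal matrix with entries $1,\eps_1/q_1,\dots,\eps_{n-1}/q_{n-1}$.

\subsection{Curvature of the product metric}

When $\kappa=0$, the metric $g_0$ is the product of a metric $g^+$ on $N^+$, which does not depend on $A$, and $p-1$ copies of the metric
\[
\frac{A\,dw\otimes d\bar w}{1+x^2},\qquad x=\re w,
\]
on $\C$. The eigenvalue of $\Theta^{(2)}$ for the latter metric is
\begin{equation}\label{flatfactor}
\frac{1+x^2}{A}\,\p_w\p_{\bar w}\log(1+x^2)=\frac{1-x^2}{2A(1+x^2)}\geq-\frac1{2A}.
\end{equation}

\begin{lemma}\label{cigar}
For the metric $g^+$, the forms $\Theta_{\p/\p z}$ and $\Theta^{(2)}$ are positive definite along the fibre $z=0$. In particular, $\Theta^{(2)}>0$ on $N^+$.
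\end{lemma}

\begin{proof}
Put $\phi_i=\eps/(H^{a_i}+|w_i|^2)$, and let the indices $i,j,k$ refer to $w_1,\dots,w_r$. The coefficients of $g^+$ are
\[
g_{z\bar z}=\frac1{H^2}\Big(1+|z|^2\sum_ia_i^2\phi_i|w_i|^2\Big),\qquad
g_{i\bar z}=-\frac{a_i\phi_i\bar w_i\,z}{H},\qquad g_{i\bar j}=\phi_i\delta_{ij}.
\]
At $z=0$ we have $\phi_i=\eps/q_i$. The only coefficients which can have nonzero $\p/\p z$-derivative there are the $g_{i\bar z}$, for which $\p_zg_{i\bar z}=-b_i$ with $b_i=a_i\phi_i\bar w_i$. Hence \eqref{chern} gives
\[
\Theta_{z\bar zz\bar z}=2-\sum_ia_i^2\phi_i|w_i|^2,\qquad
\Theta_{z\bar zi\bar z}=0,\qquad
\Theta_{z\bar zi\bar j}=\frac{a_i\phi_i}{q_i}\,\delta_{ij}+b_i\bar b_j .
\]
Since $\phi_i|w_i|^2\leq\eps$, the first entry is at least $1$. So $\Theta_{\p/\p z}>0$.

The form $\Theta_{\p/\p w_k}$ depends only on the restriction of the matrix $g^+$ to the fibre, where it is diagonal. Its only nonzero entry is
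\[
\Theta_{k\bar kk\bar k}=\phi_k\,\p_k\p_{\bar k}\log(1+|w_k|^2)=\phi_k/q_k^2>0 .
\]
Therefore $\Theta^{(2)}=\Theta_{\p/\p z}+\sum_k\phi_k^{-1}\Theta_{\p/\p w_k}>0$.
\end{proof}

\subsection{Estimates uniform in $\kappa$}

The metric $g_0$ shrinks the summands of $N$ at different rates. A positive $\kappa$ makes these rates comparable, which is needed in order to transplant the metric. In the next two lemmas, the constants may depend on $A$ and the $a_i$, but not on $\kappa$.

\begin{lemma}\label{bounded}
Let $x_0=(0,w^0)\in N$, and introduce coordinates $(z,\xi)$ centered at $x_0$ by
\[
w_i=w_i^0+\sqrt{q_i(x_0)}\;\xi_i .
\]
In these coordinates, $g_\kappa(x_0)=\operatorname{diag}(1,\eps_1,\dots,\eps_{n-1})$. The derivatives of order at most two at $x_0$ of the coefficients of $g_\kappa$, and of $V_\kappa/V_\kappa(x_0)$, are bounded independently of $x_0$ and $\kappa$. In particular, $|\Theta|_{g_\kappa}\leq C$ on $N$.
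\end{lemma}

\begin{proof}
After a translation we may assume that $w_i^0$ is real for $i>r$. Put $q_i^0=q_i(x_0)$ and $\zeta_i=w_i^0/\sqrt{q_i^0}$, so that $|\zeta_i|\leq1$. The function $s_i/q_i^0$ equals $H^{-a_i}|\zeta_i+\xi_i|^2$ or $(\re(\zeta_i+\xi_i))^2$, so it has bounded derivatives at the origin. By \eqref{kq}, the same is true of
\[
\frac{q_i}{q_i^0}=\frac1{q_i^0}+\frac{s_i}{q_i^0}+\sum_k\frac{\kappa q_k^0}{q_i^0}\cdot\frac{s_k}{q_k^0},
\]
and this function equals $1$ at the origin. Finally,
\[
Dw_i/\sqrt{q_i^0}=d\xi_i-a_iH^{-1}(\zeta_i+\xi_i)\bar z\,dz .
\]
The assertions now follow from \eqref{model}.
\end{proof}

\begin{lemma}\label{lyap}
Let $\Delta$ be the Laplacian of $g_\kappa$.
\begin{description}
\item[(1)] There are $c,C>0$ such that $\Delta V_\kappa\leq-cV_\kappa+C$ on $N$ for all sufficiently small $\kappa$.
\item[(2)] Let $\kappa=0$ and $V^+=\sum_{i\leq r}q_i^\gamma$. Then $\Delta V^+\leq-1$ outside a compact subset of $N^+$, and $\Delta q_i^\gamma\leq1/A$ for $i>r$.
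\end{description}
\end{lemma}

\begin{proof}
At $z=0$ we have $\Delta=\p_z\p_{\bar z}+\sum_k(q_k/\eps_k)\p_k\p_{\bar k}$. Put $e_k=1$ for $k\leq r$ and $e_k=\frac12$ for $k>r$. Then
\[
\Delta s_k=-a_ks_k+\frac{e_kq_k}{\eps_k},\qquad
|\p q_i|^2\geq\frac{q_i}{\eps_i}|\p_iq_i|^2=\frac{q_i}{\eps_i}(1+\kappa)^2s_i\geq\frac{q_is_i}{\eps_i}.
\]
It follows that
\begin{align}
\Delta q_i^\gamma&=\gamma q_i^{\gamma-1}\Big(\Delta s_i+\kappa\sum_k\Delta s_k-(1-\gamma)\frac{|\p q_i|^2}{q_i}\Big)\notag\\
&\leq\gamma q_i^{\gamma-1}\Big(-\nu_is_i+\frac{\ell}{\eps_i}+\sum_k\frac{\kappa q_k}{\eps_k}\Big),
\qquad \nu_i=a_i+\frac{1-\gamma-e_i}{\eps_i}.\label{drift}
\end{align}
Here $\nu_i=a_i-\frac12\geq\frac12$ for $i\leq r$, and $\nu_i\geq\frac1{4A}$ for $i>r$.

If $\kappa=0$, the bound in \eqref{drift} is $\gamma(1+s_i)^{\gamma-1}(-\nu_is_i+1/\eps_i)$. This is at most $1/\eps_i$, and it tends to $-\infty$ as $s_i\to\infty$. So (2) holds.

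In general, we use $s_i=q_i-\ell$, \eqref{kq} and $q_i^{\gamma-1}\ell\leq\ell^\gamma$ to get
\[
\Delta q_i^\gamma\leq-\gamma\nu_iq_i^\gamma+C\ell^\gamma .
\]
We sum over $i$. Since $\ell^\gamma\leq1+\kappa^\gamma s^\gamma\leq1+\kappa^\gamma V_\kappa$, we obtain (1).
\end{proof}

\begin{proposition}\label{modelpos}
There are $A\geq1$, $0<\kappa\leq1$ and $\delta,c>0$ such that
\[
P(g_\kappa,\delta V_\kappa)\geq c\,V_\kappa\quad\text{on }N.
\]
\end{proposition}

\begin{proof}
We choose $\delta$, $A$ and $\kappa$ in this order. Let $\lambda^+$ be the smallest eigenvalue of $\Theta^{(2)}$ for $g^+$. It is continuous, and it is positive by Lemma \ref{cigar}. By Lemma \ref{lyap}(2), there are $0<\delta\leq1$ and $c_1>0$, independent of $A$, such that
\[
\lambda^+-p\delta\,\Delta V^+\geq c_1\quad\text{on }N^+ .
\]
Among any $p$ eigenvalues of $\Theta^{(2)}$ for the product metric $g_0$, at least one comes from $N^+$. By \eqref{flatfactor} and Lemma \ref{lyap}(2), we thus have for $g_0$
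\[
\sigma_p(\Theta^{(2)})-p\delta\,\Delta V_0\geq c_1-\frac{p-1}{2A}-\frac{p(p-1)}{A}.
\]
We fix $A$ so that the right side is positive. Next take $v=\p/\p z$ at $z=0$. The form $\Theta_v$ is positive definite on $TN^+$ and zero on the other $p-1$ factors, so $\sigma_p(\Theta_v)>0$. Also
\[
(V_0)_{v\bar v}=-\gamma\sum_ia_is_iq_i^{\gamma-1}\leq0 .
\]
Hence $P(g_0,\delta V_0)>0$ on $N$.

By Lemmas \ref{conf}(2), \ref{bounded} and \ref{lyap}(1), and since $V_\kappa\geq s^\gamma$, there are $R,c_2>0$ such that for all small $\kappa$,
\[
P(g_\kappa,\delta V_\kappa)\geq c_2V_\kappa\quad\text{on }\{s\geq R\}.
\]
The set $\{s\leq R\}$ is compact modulo imaginary translations. On this set $V_\kappa$ is bounded, and $P(g_\kappa,\delta V_\kappa)$ converges uniformly to $P(g_0,\delta V_0)$ as $\kappa\to0$. So any sufficiently small $\kappa>0$ has the required property.
\end{proof}

\section{Existence theorems on compact complex manifolds}\label{sec:exist}

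\subsection{Transplanting the model}

From now on $A$, $\kappa$ and $\delta$ are fixed as in Proposition \ref{modelpos}. For $0\leq t\leq1$, put
\[
q_{i,t}=t^2+s_i+\kappa s,\qquad
G_t=\frac{dz\otimes d\bar z}{H^2}+\sum_i\frac{\eps_i\,Dw_i\otimes\overline{Dw_i}}{H^{a_i}\,q_{i,t}},\qquad
W_t=\sum_iq_{i,t}^\gamma .
\]
For $t>0$, let $u_t=\delta t^{-2\gamma}W_t$. Then $G_t$ and $u_t$ are the pull-backs of $g_\kappa$ and $\delta V_\kappa$ under the dilation $(z,w)\mapsto(z,w/t)$. Therefore, with constants independent of $t$,
\begin{equation}\label{scaled}
|\Theta|_{G_t}\leq C,\qquad u_t\geq\delta,\qquad P(G_t,u_t)\geq c\,u_t .
\end{equation}
All these objects descend to
\[
X=N^+\times\big(\C/2\pi\sq\,\Z\big)^{p-1}.
\]
Let $J_0$ be the complex structure of $X$. The sets $X_R=\{s\leq R\}\subset X$ are compact. The set
\[
\Sigma=\{s=0\}\cong\PP^1\times(S^1)^{p-1}
\]
is a union of holomorphic curves $\PP^1\times\{y\}$. Away from $\Sigma$, the metric $G_t$ and the function $W_t$ are smooth up to $t=0$.

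A neighborhood of a rational curve is in general not biholomorphic to a neighborhood of the zero section of its normal bundle. The following notion measures the difference.

\begin{definition}
A complex structure $J$ on a neighborhood of $X_1$ is \emph{$\eta$-admissible} if
\begin{description}
\item[(a)] $\|J-J_0\|_{C^3(X_1)}\leq\eta$, the norm being taken with respect to $G_1$;
\item[(b)] $J=J_0$ on vectors tangent to the curves $\PP^1\times\{y\}\subset\Sigma$.
\end{description}
We denote by $G_t^J$ the Hermitian metric for $J$ whose Riemannian metric is the $J$-invariant part of the Riemannian metric of $G_t$.
\end{definition}

\begin{lemma}\label{embed}
Let $M$ be a complex manifold containing a smooth rational curve with normal bundle $N$. For every $\eta>0$, there is a diffeomorphism from a neighborhood of $X_1$ onto an open subset of $M$ which pulls back the complex structure of $M$ to an $\eta$-admissible one.
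\end{lemma}

\begin{proof}
See the Appendix.
\end{proof}

\begin{lemma}\label{perturb}
There are $\eta,c,C>0$ such that, for every $\eta$-admissible $J$ and every $0<t\leq1$,
\[
|\Theta|_{G_t^J}\leq C\quad\text{and}\quad P(G^J_t,u_t)\geq c\,u_t\qquad\text{on }X_1 .
\]
\end{lemma}

\begin{proof}
See the Appendix.
\end{proof}

\subsection{The proof of Theorem \ref{exist}}

If $n=1$, then $M=\PP^1$ and we take the Fubini-Study metric. Let $n\geq2$. By \eqref{mono}, we may assume that the normal bundle has exactly $p-1$ trivial summands, so that it is the bundle $N$ of Section \ref{sec:model}. Fix $\eta$ as in Lemma \ref{perturb}. By Lemma \ref{embed}, we identify a neighborhood of $X_1$ with an open subset of $M$, whose complex structure $J$ is $\eta$-admissible. This identification is now fixed, and only $t$ will vary.

\medskip\noindent\textbf{Step 1. Extension of the metric.}
Let $g_M$ be any Hermitian metric on $M$. Let $\chi:M\to[0,1]$ be a smooth function which equals $1$ near $X_{1/2}$ and is supported in the interior of $X_1$. Put
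\[
\hat G_t=\chi G_t^J+(1-\chi)g_M .
\]
For $t>0$ this is a Hermitian metric on $M$; we write $\Delta_t$ for its Laplacian. As $t\to0$, it converges smoothly on compact subsets of $M\setminus\Sigma$ to a Hermitian metric $\hat G_0$.

The function $W_0$ is continuous on $X_1$, vanishes on $\Sigma$, and satisfies $s^\gamma\leq W_0\leq W_t$. Also $W_t\to W_0$ uniformly on $X_1$. Let $b=2^{-\gamma}/4$, and set
\[
U=\{x\in X_1:W_0(x)<b\},\qquad U'=\{x\in X_1:W_0(x)<4b\},\qquad K=M\setminus U .
\]
Then $\Sigma\subset U\subset U'\subset X_{1/2}$, and $K$ is a compact subset of $M\setminus\Sigma$. So the curvature of $\hat G_t$ is bounded on $K$, uniformly in $t$.

\medskip\noindent\textbf{Step 2. Extension of the function.}
On $X_{1/2}$, Lemmas \ref{perturb} and \ref{conf}(3) give $c\,u_t\leq C-p\Delta_tu_t$. Multiplying by $t^{2\gamma}/\delta$, we find
\[
p\,\Delta_tW_t\leq-cW_t+Ct^{2\gamma}/\delta .
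\]
Since $W_t\geq b$ on $U'\setminus U$, there is $c_1>0$ such that for all small $t$,
\begin{equation}\label{shell}
\Delta_tW_t\leq-c_1\quad\text{on }U'\setminus U .
\end{equation}

We apply Lemma \ref{super} to a Hermitian metric on $M$ which agrees with $\hat G_0$ near $K$. After multiplying the resulting function by a small positive number and adding $5b/2$, we get $f\in C^\infty(M,\R)$ and $c_2>0$, both independent of $t$, such that for all small $t$,
\begin{equation}\label{outer}
2b<f<3b\quad\text{on }M,\qquad\Delta_tf\leq-c_2\quad\text{on }K .
\end{equation}
Using the regularized minimum with $\tau=b/2$, define
\[
\hat W_t=\begin{cases}\rmin(W_t,f)&\text{on }U',\\ f&\text{on }M\setminus U'.\end{cases}
\]
Near the boundary of $U'$ we have $W_t>7b/2>f+\tau$, so $\hat W_t$ is smooth. For small $t$ we have $W_t<3b/2<f-\tau$ on $U$, so $\hat W_t=W_t$ there. By \eqref{regmin}, \eqref{shell} and \eqref{outer},
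\[
\Delta_t\hat W_t\leq-c_3\quad\text{on }K,\qquad c_3=\min(c_1,c_2).
\]

\medskip\noindent\textbf{Step 3. The conformal change.}
Let $\hat u_t=\delta t^{-2\gamma}\hat W_t$. On $U$ we have $P(\hat G_t,\hat u_t)=P(G_t^J,u_t)>0$ by Lemma \ref{perturb}. On $K$, Lemma \ref{conf}(2) gives
\[
P(\hat G_t,\hat u_t)\geq-C+\frac{c_3\delta}{n}\,t^{-2\gamma},
\]
where $C$ is independent of $t$. This is positive for small $t$. By Lemma \ref{conf}(1), the metric $e^{\hat u_t}\hat G_t$ then has the required properties. \qed

\section{Vanishing theorems and their converses}\label{sec:van}

We use the following known results.
\begin{description}
\item[(A)] (\cite{Ca1}, \cite{KMM}, \cite{GHS}; see \cite{Ca2} for the class $\mathcal C$.) Every manifold $M$ in the class $\mathcal C$ has a \emph{rational quotient} $\pi:M\dashrightarrow Z$. Here $Z$ is a compact K\"ahler manifold which is a point or is not uniruled. The map $\pi$ restricts to a proper holomorphic submersion between dense Zariski open subsets. Its general fibre is bimeromorphic to a rationally connected projective manifold.
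\item[(B)] (\cite{BDPP} in the projective case, \cite{Ou} in general.) The canonical bundle of a compact K\"ahler manifold which is not uniruled is pseudo-effective.
\item[(C)] (\cite{Kod}, applied to the graph of $f$.) Let $f:\PP^1\to M$ be a holomorphic map to a complex manifold with $H^1(\PP^1,f^*TM)=0$. Then the holomorphic maps near $f$ form a complex manifold, whose tangent space at each of its points $f'$ is $H^0(\PP^1,f'^*TM)$.
\end{description}

The next lemma is standard for projective manifolds (\cite{Kol}). We include the argument, since $F$ may be only Moishezon.

\begin{lemma}\label{curve}
Let $F$ be a compact complex manifold of positive dimension which is bimeromorphic to a rationally connected projective manifold. Then $F$ contains a smooth rational curve whose normal bundle is a sum of line bundles of positive degree.
\end{lemma}

\begin{proof}
If $\dim F=1$, take $F$ itself. If $\dim F=2$, then $F$ is an iterated blow-up of $\PP^2$ or of a Hirzebruch surface. Take a line, or a section of positive self-intersection, which avoids the centers.

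Let $\dim F\geq3$, and choose a modification $F'\to F$ with $F'$ smooth, projective and rationally connected. Through a general point of $F'$ there is a rational curve on which $TF'$ is ample (\cite[IV.3]{Kol}). Its image is a map $f:\PP^1\to F$ such that $f^*TF$ contains an ample subsheaf of full rank. Hence $f^*TF$ is ample.

Let $S$ be a small neighborhood of $f$ in the manifold given by (C). For $f'\in S$ we have $H^1(\PP^1,f'^*TF\otimes\sO(-2))=0$. Therefore the maps
\[
(f',x,y)\mapsto(f'(x),f'(y))\in F\times F,\qquad (f',v)\mapsto df'(v)\in TF
\]
are submersions, where $x\neq y$ in $\PP^1$ and $0\neq v\in T\PP^1$. The preimages of the diagonal and of the zero section have dimension $\dim S+2-\dim F<\dim S$. So almost every $f'\in S$ is an embedding. Its normal bundle is a quotient of an ample bundle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The implication (5)$\Rightarrow$(1) is contained in Theorem \ref{exist}, and (1)$\Rightarrow$(2) is trivial.

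(2)$\Rightarrow$(3). The hypothesis is unchanged by a conformal change of $\omega$, so we assume that $\omega$ is Gauduchon. Since $L$ is pseudo-effective, its degree with respect to $\omega$ is nonnegative. By Gauduchon's theorem, $L$ has a smooth metric for which $\Tr_\omega R^L$ is a nonnegative constant. Give $E=(\Omega_M^q)^{\otimes m}\otimes L^{-1}$ the induced metric. By \eqref{mono}, all eigenvalues of $\Tr_\omega R^E$ are at most $-m\,\sigma_p(\Tr_\omega\Theta^h)$. Thus $\Tr_\omega R^E$ is nonpositive everywhere and negative somewhere. The vanishing theorem \cite[Theorem 1.1]{LY} gives $H^0(M,E)=0$.

(3)$\Rightarrow$(4). Suppose that $k=\dim Z\geq p$. By (A) and (B), $K_Z$ is pseudo-effective. Choose a modification $\mu:M'\to M$, with $M'$ smooth, such that $\pi'=\pi\circ\mu$ is holomorphic. The line bundle $\pi'^*K_Z$ is pseudo-effective and has a nonzero map to $\Omega^k_{M'}$. Let $L=(\mu_*\pi'^*K_Z)^{**}$, which is a line bundle on $M$. The map $\mu$ is an isomorphism over the complement of an analytic set of codimension at least two. Plurisubharmonic weights and holomorphic sections extend across such a set. Hence $L$ is pseudo-effective and $H^0(M,\Omega_M^k\otimes L^{-1})\neq0$, contradicting (3).

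(4)$\Rightarrow$(5). Let $k=\dim Z<p\leq n$. A general fibre $F$ of $\pi$ has positive dimension and trivial normal bundle. Let $\Gamma\subset F$ be the curve given by Lemma \ref{curve}. The sequence
\[
0\longrightarrow N_{\Gamma/F}\longrightarrow N_{\Gamma/M}\longrightarrow\sO^{\oplus k}\longrightarrow0
\]
splits, because $H^1(\Gamma,N_{\Gamma/F})=0$. So $\Gamma$ is as in (5).
\end{proof}

\begin{proof}[Proof of Corollary \ref{RC}]
For $p=1$, condition (4) says that $M$ is bimeromorphic to a rationally connected projective manifold. A K\"ahler manifold with this property is Moishezon, hence projective, and it is rationally connected.
\end{proof}

\begin{remark}
If $Z$ has nonnegative Kodaira dimension, then it is enough to take $L=\sO_M$ in (3). Indeed, a section of $K_Z^{m}$ pulls back to a section of $(\Omega_M^{\dim Z})^{\otimes m}$. A proof of the nonvanishing conjecture for projective manifolds has been announced in \cite{OAI}; none of our theorems uses it. Granting it, a compact K\"ahler manifold has a Hermitian metric with $\Theta^{(2)}>0$ if and only if $H^0(M,(\Omega^1_M)^{\otimes m})=0$ for all $m\geq1$. Here $M$ and $Z$ are projective because $H^{2,0}(M)=0$.
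\end{remark}

\section{Examples of non-K\"ahler manifolds with positive curvature}

\begin{example}[Twistor spaces]\label{twistor}
Let $Y$ be a compact oriented four-manifold with an anti-self-dual conformal structure. Its twistor space $M$ is a compact complex threefold and an $S^2$-bundle over $Y$. The fibres are smooth rational curves with normal bundle $\sO(1)\oplus\sO(1)$ (\cite{AHS}). By Theorem \ref{exist}, every such $M$ has a Hermitian metric with $\Theta^{(2)}>0$. No sign condition on the scalar curvature of $Y$ is needed.
\end{example}

\begin{proof}[Proof of Corollary \ref{groups}]
A finitely presented group is the fundamental group of a closed oriented four-manifold. By Taubes' theorem (\cite{Ta}), the connected sum $Y$ of this manifold with sufficiently many copies of $\overline{\C\PP^2}$ is anti-self-dual. The twistor space $M$ of $Y$ has the same fundamental group. Now take the product of the metric in Example \ref{twistor} with the Fubini-Study metric on $\PP^{n-3}$.
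\end{proof}

\begin{example}[Hopf manifolds]\label{hopf}
The standard metric on the Hopf manifold $S^{2n-1}\times S^1$, $n\geq2$, has $\Theta^{(2)}>0$ (\cite[Section 6]{LY}). Its universal cover is $\C^n\setminus\{0\}$, so it contains no rational curve. Thus (1) does not imply (5) in Theorem \ref{main} for general compact complex manifolds.
\end{example}

\section{Appendix: The proofs of the approximation lemmas}

\begin{proof}[Proof of Lemma \ref{embed}]
Let $\Gamma\cong\PP^1$ be the curve. In the sequence
\[
0\longrightarrow T\Gamma\longrightarrow TM|_\Gamma\longrightarrow N\longrightarrow0
\]
we have $H^1(T\Gamma)=H^1(N)=0$. So $H^1(TM|_\Gamma)=0$, and the unit sections of the $p-1$ trivial summands of $N$ lift to holomorphic sections of $TM|_\Gamma$. By (C) of Section \ref{sec:van}, there are a ball $B\subset\C^{p-1}$ and a holomorphic map $f:\PP^1\times B\to M$ such that $f(\cdot,0)$ is the inclusion of $\Gamma$ and the derivatives $\p f/\p y_j(\cdot,0)$ are these lifts.

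Choose smooth complex linear bundle maps $\iota_y:N^+\to f(\cdot,y)^*TM$, depending smoothly on $y$, such that $\iota_0$ lifts the inclusion $N^+\subset N$. Using any Riemannian metric on $M$, define
\[
\Psi(z,w',y)=\exp_{f(z,y)}(\iota_yw'),\qquad (z,w')\in N^+,\ y\in B .
\]
Along the zero section of $N=N^+\times\C^{p-1}$, the differential of $\Psi$ is complex linear and induces the identity on $T\Gamma$ and on $N$. Hence $\Psi$ is a diffeomorphism from a neighborhood of the zero section onto a neighborhood of $\Gamma$. For $\theta>0$, put
\[
\Psi_\theta(z,w)=\Psi(z,\theta w),\qquad w=(w',y),
\]
and let $J_\theta$ be the pull-back under $\Psi_\theta$ of the complex structure of $M$. For small $\theta$ it is defined on any given compact subset of $N$.

Near a point of $\Gamma$, choose holomorphic coordinates $(\tilde z,\tilde w)$ on $M$ such that $\Gamma=\{\tilde w=0\}$, $\tilde z=z$ on $\Gamma$, and the $\p/\p\tilde w_i$ project to the frame of $N$ which defines the $w_i$. Then
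\[
\tilde z\circ\Psi=z+O(|w|),\qquad\tilde w\circ\Psi=w+O(|w|^2).
\]
By Taylor's formula, the $J_\theta$-holomorphic coordinates $(\tilde z,\tilde w/\theta)\circ\Psi_\theta$ converge to $(z,w)$, smoothly on compact sets, as $\theta\to0$. Therefore $J_\theta$ converges smoothly on compact sets to the complex structure of $N$. Moreover, on each curve $\{w'=0,\ y=\text{const}\}$ the map $\Psi_\theta$ equals $f(\cdot,\theta y)$, which is holomorphic.

Finally, embed $X$ holomorphically in $N$ by $w_i\mapsto e^{w_i}$ for $i>r$, keeping the other coordinates. The curves in $\Sigma$ are sent to curves of the above form. For small $\theta$, the composition with $\Psi_\theta$ is the required map.
\end{proof}

\begin{proof}[Proof of Lemma \ref{perturb}]
All constants below are independent of $t$, of $J$, of $\eta\leq1$ and of the point $x_0\in X_1$. The group $SU(2)$ preserves $G_t$, $u_t$ and the class of $\eta$-admissible structures. So we may assume that $x_0=(0,w^0)$. Put
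\[
\rho=\big(t^2+s(x_0)\big)^{1/2}\leq\sqrt2,\qquad\rho_i=q_{i,t}(x_0)^{1/2}.
\]
Since $\kappa>0$ is fixed, these scales are comparable:
\begin{equation}\label{comparable}
\sqrt\kappa\,\rho\leq\rho_i\leq\sqrt2\,\rho .
\end{equation}
Introduce coordinates $(z,\xi)$ by $w_i=w_i^0+\rho_i\xi_i$. They correspond, under the dilation $w\mapsto w/t$, to the coordinates of Lemma \ref{bounded}. In these coordinates, $G_t(x_0)$ is a fixed matrix, and the $2$-jets of $G_t$ and of $u_t/u_t(x_0)$ at $x_0$ are bounded.

We claim that the $2$-jet of $T=J-J_0$ at $x_0$ is $O(\eta)$ in the coordinates $(z,\xi)$. Write $T$ as a real matrix in the coordinates $(z,w)$. Its entries, and their derivatives up to order three, are $O(\eta)$. Passing to $(z,\xi)$ multiplies the entries by $1$, $\rho_i$, $\rho_i/\rho_j$ or $1/\rho_j$, and each $\xi$-derivative gives a further factor $O(\rho)$. By \eqref{comparable}, only the factor $1/\rho_j$ can be large. It occurs in the block $T'$ which sends the $z$-directions to the $w$-directions. So it remains to prove that the pure $z$- and $\bar z$-derivatives of $T'$ of order at most two are $O(\eta\rho)$ at $x_0$.

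In the coordinates $(z,w)$,
\[
\Sigma=\{w_i=0\text{ for }i\leq r,\ \ \re w_i=0\text{ for }i>r\},
\]
and the curves in $\Sigma$ are given by $w=\text{const}$. By admissibility (b), $T'$ vanishes on $\Sigma$, and hence so do all its $z$- and $\bar z$-derivatives. The point $x_0$ is joined to $\Sigma$ by a segment in the fibre $z=0$ which lies in $X_1$ and has length $s(x_0)^{1/2}\leq\rho$. The mean value theorem and admissibility (a) now prove the claim.

Consequently the $2$-jets at $x_0$ of the Riemannian metrics of $G_t^J$ and $G_t$ also differ by $O(\eta)$. The Chern connection is the Levi-Civita connection plus a term which is algebraic in the metric, the complex structure and $d\omega$. So the Chern curvature is a universal smooth function of the $2$-jets of the metric and the complex structure. Also
\[
\sq\,\p\bp u=-\tfrac12\,d(du\circ J)
\]
is linear in the first two derivatives of $u$, with coefficients depending only on the $1$-jet of $J$.

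For small $\eta$, choose unitary frames for $G_t^J$ and $G_t$ at $x_0$ which differ by $O(\eta)$. In these frames, the components of the two curvature tensors differ by $O(\eta)$, and those of the two complex Hessians of $u_t$ differ by $O(\eta\,u_t(x_0))$. Since $P$ is Lipschitz in these components and $u_t\geq\delta$,
\[
\big|P(G_t^J,u_t)-P(G_t,u_t)\big|\leq C\eta\,u_t\quad\text{at }x_0 .
\]
For small $\eta$, the lemma follows from \eqref{scaled}.
\end{proof}

\end{document}
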